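\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{thm}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\mathrm d}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The maximal number of nodes of a surface in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any algebraically closed field of positive characteristic, the largest number of nodes on a nodal surface of degree $d$ in $\P^3$ is asymptotic to $d^3/2$. Thus the classical bound coming from polar curves is asymptotically sharp, which is known to be false over $\C$. We also prove that this bound is asymptotically sharp for hypersurfaces of every dimension, along an infinite sequence of degrees.
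\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

How many nodes can a surface of degree $d$ in $\P^3$ have? The question goes back to Salmon, Cayley and Kummer; see \cite{Labs} for its history. Denote the maximum by $\mu_3(d)$, and denote by $\mu_n(d)$ its analogue for hypersurfaces in $\P^n$. Intersecting with general polars gives
$$\mu_n(d)\le \tfrac12\, d(d-1)^{n-1}$$
in every characteristic. Over $\C$, Basset \cite{Bas} improved the lower order terms for $n=3$, and the constant $1/2$ was later found to be too large. Miyaoka \cite{Mi} proved that $\mu_3(d)\le \frac49 d(d-1)^2$, and Varchenko \cite{Va} obtained a bound for $\mu_n(d)$ whose leading constant tends to $0$ with $1/n$. In the other direction, Chmutov \cite{Ch} constructed complex surfaces with $\frac5{12}d^3+O(d^2)$ nodes.

The arguments of Miyaoka and Varchenko need characteristic zero. In characteristic $p>0$ one has the polar bound on one side, and reductions of complex examples on the other. When $p=2$, inseparable double covers are a further rich source of nodes; see Catanese and Sch\"utt \cite{CS} for quartics. When $p$ is odd, the corresponding covers have singularities of type $A_{p-1}$ instead, and we know of no earlier construction with a constant larger than $5/12$.

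Here we settle the asymptotic problem in every positive characteristic. The answer does not depend on $p$:
$$\lim_{d\to\infty}\mu_3(d)/d^3=1/2.$$

More precisely, in Theorem \ref{main} we determine the growth, with an explicit error term, for nodal surfaces in any smooth projective threefold. The starting point is Theorem \ref{basic}, which gives for each power $q$ of $p$ a nodal hypersurface of degree $q+1$ in $\P^n$ with at least $q^n/2$ nodes. For odd $q$ its equation is
$$\sum_{i=0}^n c_iy_i^{q+1}=\Bigl(\sum_{i=0}^n c_iy_i^2\Bigr)^{(q+1)/2}$$
for suitable $c_i\in\F_q^\times$. In Theorem \ref{higher} we deduce that $\limsup_d\mu_n(d)/d^n=1/2$ for all $n$. For $n\ge4$ we do not prove that this upper limit is a limit. Some small cases are listed in \S\ref{sec:special}. They include an octic surface with $175$ nodes in characteristic $7$ and a quintic threefold with $136$ nodes in characteristic $2$, neither of which can exist over $\C$.

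Several ingredients have antecedents. Our hypersurface is the quotient by a reflection of a complete intersection of type $(2,q+1)$, of the kind that arises in the theory of Deligne and Lusztig \cite{DL}. For the split quadric in $\P^5$ and $q=p$, this complete intersection and its singular points were studied by Ekedahl \cite{Ek}. For $n=2$, the equation above includes the curve of Ballico and Hefez \cite{BH}, in the form found by Hoang and Shimada \cite{HS}. Multiplying nodes by pulling back along a finite map is an idea of B.~Segre, cf.\ \cite{Labs}. Pullback alone reaches only the degrees divisible by $q+1$. To reach all degrees, we show in \S\ref{sec:pencil} that our surface moves in a \emph{linear} pencil, all but one of whose members are surfaces of the same kind, and we pull back the total space of the pencil.

\section{The basic setting}

\subsection*{1A. Nodes and the polar bound}
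Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $q>1$ is a power of $p$. For a quadratic form $Q$ we write
$$\la x,x'\ra:=Q(x+x')-Q(x)-Q(x').$$
A vector or a subspace is \emph{isotropic} if $Q$ vanishes on it. We call $Q$ \emph{nonsingular} if $\la x,\cdot\ra\neq0$ for every isotropic $x\ne0$, that is, if the projective quadric $Q=0$ is smooth.

Let $Y$ be a smooth connected projective variety of dimension $n\ge2$, let $L$ be a very ample line bundle on $Y$, and let $D:=(L^n)$ be its degree. A divisor has a \emph{node} at $z\in Y$ if its local equation lies in $\mm_z^2$ and the image of this equation in $\mm_z^2/\mm_z^3$ is a nonsingular quadratic form on $T_zY$. A divisor is \emph{nodal} if all of its singular points are nodes; these points are then finite in number. We denote by $\mu(Y,L,d)$ the largest number of nodes of a nodal member of $|L^{\otimes d}|$, so that $\mu_n(d)=\mu(\P^n,\sO(1),d)$.

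Fix an integer $c$ such that $T_Y\otimes L^{\otimes c}$ is globally generated. For $(\P^n,\sO(1))$ we take $c=-1$. The following bound is classical; we include a proof valid in all characteristics.

\begin{lem}\label{polar}
If $X\in|L^{\otimes d}|$ has finitely many singular points, then their number is at most $\frac12D\,d(d+c)^{n-1}$.
\end{lem}

\begin{proof}
The derivative of an equation of $X$ is a well defined section of $(\Omega_Y\otimes L^{\otimes d})|_X$, which vanishes exactly at the singular points. Contracting it with the sections of $T_Y\otimes L^{\otimes c}$, we get a space of sections of $L^{\otimes(d+c)}|_X$ whose common zeros are the singular points. As this set is finite, $n-1$ general sections $g_1,\ldots,g_{n-1}$ in the space cut out a finite subscheme of $X$. Since $X$ is Cohen--Macaulay, this subscheme has length $D\,d(d+c)^{n-1}$. Its length at a singular point $z$ is at least $2$. [Otherwise the $g_i$ would generate the maximal ideal of $\sO_{X,z}$, and this ring would be regular.]
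\end{proof}

\subsection*{1B. Statements of theorems}

\begin{thm}\label{main}
Suppose that $\dim Y=3$. Then for every $d\ge1$ we have
$$\tfrac12D\bigl(d^3-6\sqrt p\,d^{5/2}\bigr)\ \le\ \mu(Y,L,d)\ \le\ \tfrac12D\,d(d+c)^2.$$
In particular, $\mu_3(d)\sim d^3/2$ as $d\to\infty$.
\end{thm}

For $n\ge2$, we define
$$N_n(q):=\begin{cases} q^n/2, & \text{if $p=2$ and $n$ is odd},\\
(q^n+q^{\lfloor n/2\rfloor})/2, & \text{otherwise}.\end{cases}$$

\begin{thm}\label{basic}
For every $n\ge2$ and every $q$, there is a nodal hypersurface of degree $q+1$ in $\P^n$ with exactly $N_n(q)$ nodes. The hypersurface and all of its nodes are defined over $\F_q$. Thus for $d=q+1$ we have
$$\tfrac12(d-1)^n\le\mu_n(d)\le\tfrac12\,d(d-1)^{n-1}.$$
\end{thm}

\begin{thm}\label{higher}
Let $\dim Y=n\ge2$. For every $q$ and every integer $b\ge1$, the linear system $|L^{\otimes b(q+1)}|$ has a nodal member with exactly $D\,b^nN_n(q)$ nodes. Consequently
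$$\limsup_{d\to\infty}\mu(Y,L,d)/d^n=D/2.$$
\end{thm}

\section{Quadrics and Frobenius maps}

In this section, $V$ is a $k$-vector space of dimension $n+2\ge4$, $Q$ is a nonsingular quadratic form on $V$, and $\sQ\subset\P(V)$ is the quadric of isotropic lines. By a \emph{Frobenius map} we mean an additive bijection $F:V\to V$ such that
$$F(\lambda x)=\lambda^qFx,\qquad Q(Fx)=Q(x)^q$$
for all $\lambda\in k$ and $x\in V$. Then $\la Fx,Fx'\ra=\la x,x'\ra^q$. The coordinates of $Fx$ are linear forms in the $q^{\mathrm{th}}$ powers of the coordinates of $x$. Hence
$$B_F(x):=\la x,Fx\ra$$
is a form of degree $q+1$, whose differential at $x$ is $\la\cdot,Fx\ra$.

\subsection*{2A. The divisor $B_F=0$}

\begin{lem}\label{local}
The following statements hold.
\begin{enumerate}[\rm(i)]
\item Let $F_t$, $t\in\A^1$, be Frobenius maps whose matrix entries are polynomials in $t$. Suppose that $F_{t_0}$ fixes the point $[x_0]\in\sQ$. Then near $(t_0,[x_0])$ in $\A^1\times\sQ$, the divisor $B_{F_t}=0$ has an equation $Q_0(u_1,\ldots,u_n)=0$, where $Q_0$ is nonsingular and the $u_i$ restrict to local coordinates on $\{t_0\}\times\sQ$ centered at $[x_0]$.
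\item For any Frobenius map $F$, the divisor $B_F=0$ on $\sQ$ is nodal, and its nodes are the points of $\sQ$ fixed by $F$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose an isotropic $x_1$ with $\la x_0,x_1\ra=1$, and let $W$ be the orthogonal complement of $kx_0+kx_1$. Then $\dim W=n$, and $Q_0:=Q|_W$ is nonsingular. The map
$$w\mapsto[x_0+w-Q(w)x_1]$$
identifies $W$ with an open neighborhood of $[x_0]$ in $\sQ$. We write $w(x)$ for the coordinate of a point $[x]$ of this neighborhood. For $w,w'\in W$ we have
$$\la x_0+w-Q(w)x_1,\ x_0+w'-Q(w')x_1\ra=\la w,w'\ra-Q(w)-Q(w')=-Q_0(w-w').$$
So near $(t_0,[x_0])$ our divisor has the equation
\begin{equation}\label{chart}
Q_0(u)=0,\qquad u:=w(x)-w(F_tx).
\end{equation}
For fixed $t$, the map $w(F_tx)$ has zero differential. Hence $u$ vanishes at $(t_0,[x_0])$, and has the same differential along $\sQ$ as $w$.

\smallskip
(ii) By (i), applied to a constant family, the fixed points are nodes. Conversely, let $[x]$ be a singular point. Then $\la\cdot,Fx\ra=\lambda\la\cdot,x\ra$ for some $\lambda\in k$. The vector $Fx-\lambda x$ is thus orthogonal to $V$. It is also isotropic, because
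$$Q(Fx-\lambda x)=Q(x)^q-\lambda B_F(x)+\lambda^2Q(x)=0.$$
Since $Q$ is nonsingular, $Fx=\lambda x$.
\end{proof}

\subsection*{2B. Dividing by a reflection}
Fix $e\in V$ such that $Q(e)=1$ and the linear form $\ell:=\la\cdot,e\ra$ is nonzero. [The second condition is automatic if $p$ is odd.] The reflection
$$\iota(x):=x-\ell(x)e$$
is an isometry of order $2$. Projection from $[e]$ is a finite morphism
$$\pi:\sQ\to\P(V/ke)\cong\P^n$$
of degree $2$, whose fibers are the orbits of $\iota$. As $\ell$ is the derivative of $Q$ in the direction $e$, the morphism $\pi$ is \'etale at the points where $\ell\ne0$, and these points are not fixed by $\iota$.

\begin{prop}\label{descend}
Let $F$ be a Frobenius map with $Fe=e$. Then there is a unique form $f_F$ of degree $q+1$ on $V/ke$ such that $B_F\equiv f_F \pmod Q$. The hypersurface $f_F=0$ in $\P^n$ is nodal. Its nodes are the images of those points $[x]\in\sQ$ which are fixed by $F$ and satisfy $\ell(x)\ne0$.
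\end{prop}

\begin{proof}
Let $\xi$ be a linear form on $V$ with $\xi(e)=1$. The ring $k[V]/(Q)$ is a domain, and it is free over $k[V/ke]$ with basis $1,\xi$. Write $B_F=f+f'\xi$ in this basis. The isometry $\iota$ commutes with $F$, so it fixes $B_F$. It also fixes $f$ and $f'$, and it sends $\xi$ to $\xi-\ell$. Therefore $f'\ell=0$, whence $f'=0$. This proves the first assertion.

Suppose that $\pi([x_0])$ is a singular point of $f=0$. Then $[x_0]$ is a singular point of $B_F=0$, so it is fixed by $F$, by Lemma \ref{local}(ii). We claim that $\ell(x_0)\neq0$. Assume the contrary. In the notation of the proof of Lemma \ref{local}, we can then write $e=\lambda x_0+e'$ with $e'\in W$, and $Q_0(e')=Q(e)=1$. View $e'$ as a tangent vector to $\sQ$ at $[x_0]$. It lies in $kx_0+ke$, so it is killed by $\dd\pi$. The local equation of $f=0$ vanishes to order at least two, and so the quadratic part of its pullback vanishes on $e'$. But by \eqref{chart} that quadratic part is a nonzero multiple of $Q_0$, a contradiction.

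Finally, if $[x_0]$ is fixed by $F$ and $\ell(x_0)\ne0$, then $\pi$ is \'etale at $[x_0]$, and $\pi([x_0])$ is a node by Lemma \ref{local}(ii).
\end{proof}

\subsection*{2C. Proof of Theorem \ref{basic}}
We take $Q$ and $e$ with coefficients in $\F_q$, and let $F$ raise the coordinates to the $q^{\mathrm{th}}$ power. By Proposition \ref{descend}, the hypersurface $f_F=0$ is nodal, it and its nodes are defined over $\F_q$, and the number of nodes is $M/2$, where
$$M:=\#\{x\in\F_q^{n+2}\mid Q(x)=0,\ \ell(x)=1\}.$$

Put $m:=\lfloor n/2\rfloor$ and $r:=n+2-2m\in\{2,3\}$. We choose $Q$ to be the orthogonal sum of $m$ hyperbolic planes and a nonsingular form $R$ in $r$ variables, with $e$ in the last summand. The sum of $m$ hyperbolic planes takes each nonzero value $q^{2m-1}-q^{m-1}$ times, and it takes the value zero $q^m$ more times than that. Hence, if $M_0$ is the number of solutions of $R=0$, $\ell=1$ in $\F_q^r$, then
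$$M=q^{r-1}(q^{2m-1}-q^{m-1})+q^mM_0=q^n+q^m(M_0-q^{r-2}).$$
We now make the following choices.
\begin{enumerate}[\rm(a)]
\item If $n$ is even, take $R=xy$ and $e=(1,1)$. Then $\ell=x+y$ and $M_0=2$.
\item If $n$ and $p$ are odd, take $R=\nu(x,y)+z^2$, with $\nu$ the norm form of $\F_{q^2}/\F_q$, and $e=(0,0,1)$. Then $\ell=2z$ and $M_0=q+1$.
\item If $n$ is odd and $p=2$, take $R=xy+z^2$ and $e=(1,1,0)$. Then $\ell=x+y$ and $M_0=q$.
\end{enumerate}
In each case $M/2=N_n(q)\ge q^n/2$. The upper bound in the theorem is Lemma \ref{polar}. \qed

\section{General pullbacks}

Generic smoothness is not available in characteristic $p$. We control the singularities of pullbacks by counting conditions on $1$-jets instead.

\subsection*{3A. A transversality lemma}
Let $\G_m$ act on $\A^s$ with positive weights $m_1,\ldots,m_s$, and let $H$ be a nonzero polynomial on $\A^s$ which is homogeneous of weight $d$.

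\begin{defn}\label{nnodal}
We say that $H$ is \emph{$n$-nodal} if there is a $\G_m$-stable closed subset $\Delta\subset\A^s$ of codimension $>n$ with the following property. At every singular point of $H=0$ outside $\Delta$, we can write, \'etale locally,
$$H=(\text{unit})\cdot Q_0(u_1,\ldots,u_n),$$
where $Q_0$ is nonsingular and the $u_i$ vanish at the point and have linearly independent differentials there.
\end{defn}

Given such a $\Delta$, let $\Sigma$ be the set of singular points of $H=0$ outside $\Delta$. It is locally given by $u_1=\cdots=u_n=0$, so it is smooth of codimension $n$. It is also $\G_m$-stable. Now let $\dim Y=n$, and put
$$P:=\bigoplus_{i=1}^sH^0(Y,L^{\otimes m_i}).$$
Any $\Phi\in P$ gives a section $H(\Phi)$ of $L^{\otimes d}$. After a local trivialization of $L$, we may view $\Phi$ as a morphism to $\A^s$. We call $z\in Y$ a \emph{transverse point} of $\Phi$ if $\Phi(z)\in\Sigma$ and $\dd\Phi$ maps $T_zY$ isomorphically onto the normal space of $\Sigma$. Since $\Sigma$ is $\G_m$-stable, this does not depend on the trivialization.

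\begin{lem}\label{transverse}
Suppose that $H$ is $n$-nodal. Then the following statements hold for all $\Phi$ in a dense open subset of $P$.
\begin{enumerate}[\rm(i)]
\item $\Phi^{-1}(\Delta)$ is empty, and every point of $\Phi^{-1}(\Sigma)$ is transverse. The divisor $H(\Phi)=0$ is nodal, and its nodes are the transverse points.
\item $\Phi$ has at least as many transverse points as any $\Phi_0\in P$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Each $L^{\otimes m_i}$ is very ample. Hence for each $z\in Y$, the linear map
$$P\to k^s\oplus\Hom(T_zY,k^s),\qquad \Phi\mapsto(\Phi(z),\dd\Phi_z)$$
is surjective. Call the pair $(z,\Phi)$ bad if one of the following holds.
\begin{enumerate}[\rm(a)]
\item $\Phi(z)\in\Delta$.
\item $\Phi(z)$ is a smooth point of $H=0$, and $\dd\Phi_z$ lands in the tangent hyperplane.
\item $\Phi(z)\in\Sigma$, but $z$ is not transverse.
\end{enumerate}
Each of these conditions has codimension at least $n+1$ in the space of $1$-jets. For (a) this is the hypothesis on $\Delta$. In (b) there is one condition on the value and there are $n$ on the derivative. In (c) there are $n$ conditions on the value and there is one on the derivative. The bad pairs therefore form a constructible subset of $Y\times P$ of dimension $<\dim P$, and a general $\Phi$ belongs to no bad pair.

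For such a $\Phi$, the divisor $H(\Phi)=0$ is smooth away from the transverse points. At a transverse point the functions $u_i\circ\Phi$ are \'etale coordinates on $Y$, and so this point is a node.

\smallskip
(ii) Let $I\subset Y\times P$ be the locally closed set of pairs $(z,\Phi)$ such that $z$ is a transverse point of $\Phi$. It is locally defined by $n$ equations whose Jacobian matrix with respect to $z$ is invertible. So $I\to P$ is \'etale, separated, and of finite type. The number of points in a geometric fiber of such a morphism is lower semicontinuous \cite[18.2.8]{EGA}. As $P$ is irreducible, this number takes its maximum on a dense open subset.
\end{proof}

\subsection*{3B. Proof of Theorem \ref{higher}}
Let $f$ be the form of degree $q+1$ on $\A^{n+1}$ given by Theorem \ref{basic}, and give every variable the weight $b$. By Proposition \ref{descend} and Lemma \ref{local}(i), $f$ is $n$-nodal, with $\Delta=\{0\}$ and with $\Sigma$ the punctured cone over the nodes.

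By Lemma \ref{transverse}(i), a general $(n+1)$-tuple $\varphi$ of sections of $L^{\otimes b}$ defines a morphism $Y\to\P^n$ which is \'etale at every point lying over a node of $f=0$. Moreover the divisor $f(\varphi)=0$ is nodal, and these points are its nodes. The morphism is finite of degree $Db^n$, because $L$ is ample. So there are exactly $Db^nN_n(q)$ nodes. Taking $b=1$, letting $q\to\infty$, and using Lemma \ref{polar}, we obtain the asserted upper limit. \qed

\section{A pencil of nodal surfaces}\label{sec:pencil}

In this section $n=3$. We take $Q$, $e$ and $F$ as in \S2C, and write $f:=f_F$. Thus $f=0$ is a nodal surface in $\P^3$ with $N_3(q)\ge q^3/2$ nodes.

\subsection*{4A. Construction of the pencil}
The quadric surface $\sQ\cap\{\ell=0\}$ contains infinitely many lines, and only finitely many lines of $\P(V)$ are stable under $F$. We can therefore choose a $2$-dimensional isotropic subspace $\Lambda\subset V$, orthogonal to $e$, such that $F\Lambda\ne\Lambda$. Then $F\Lambda$ too is isotropic and orthogonal to $e$. Let $v,v'$ be a basis of $\Lambda$, and define
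$$E(x):=\la x,Fv'\ra Fv-\la x,Fv\ra Fv',\qquad
h(x):=\la x,Fv\ra\la x,v'\ra^q-\la x,Fv'\ra\la x,v\ra^q.$$
The four linear forms occurring in $h$ vanish on $e$, so $h$ is a form of degree $q+1$ on $V/ke$. We denote by $\overline\Lambda$ the image of $\Lambda$ in $V/ke$. It has dimension $2$, since $e$ is not isotropic.

\begin{lem}\label{pencil}
The following statements hold.
\begin{enumerate}[\rm(i)]
\item For every $t\in k$, the map $F_t:=(1+tE)\circ F$ is a Frobenius map fixing $e$, and $f_{F_t}=f+th$.
\item The zero locus of $\dd h$ in $V/ke$ is $\overline\Lambda$, and $h$ vanishes on $\overline\Lambda$.
\item The form $f$ does not vanish identically on $\overline\Lambda$.
\item The forms $f$ and $h$ have no common factor.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\la x,Ex\ra=0$ and $Q(Ex)=0$ for all $x$. Also $E^2=0$ and $Ee=0$. Hence $1+tE$ is an invertible isometry fixing $e$, and $F_t$ is a Frobenius map fixing $e$. Since $\la x,EFx\ra=h(x)$, we have $B_{F_t}=B_F+th$. Now use the uniqueness in Proposition \ref{descend}.

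\smallskip
(ii) The differential of $h$ at $x$ is
$$\la x,v'\ra^q\la\cdot,Fv\ra-\la x,v\ra^q\la\cdot,Fv'\ra.$$
The forms $\la\cdot,Fv\ra$ and $\la\cdot,Fv'\ra$ are linearly independent, because $Q$ is nonsingular and $F\Lambda$ is isotropic. So $\dd h$ vanishes at $x$ if and only if $x\in\Lambda^\perp$, and then $h(x)=0$. The forms $\la\cdot,v\ra$ and $\la\cdot,v'\ra$ are independent for the same reason. Thus $\Lambda^\perp$ has dimension $3$, and so it equals $\Lambda\oplus ke$.

\smallskip
(iii) On $\Lambda$ the form $f$ agrees with $B_F$, and
$$B_F(\lambda v+\lambda'v')=\lambda^{q+1}\la v,Fv\ra+\lambda\lambda'^q\la v,Fv'\ra+\lambda^q\lambda'\la v',Fv\ra+\lambda'^{q+1}\la v',Fv'\ra.$$
If this polynomial were zero, then $\Lambda$ would be orthogonal to $F\Lambda$. In that case $\Lambda+F\Lambda$ would be isotropic of dimension at least $3$. But a smooth quadric threefold contains no plane.

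\smallskip
(iv) The surface $f=0$ has only finitely many singular points, so $f$ is irreducible. By (ii) and (iii), $h$ is nonzero and is not proportional to $f$. The two forms have the same degree, whence the claim.
\end{proof}

\begin{prop}\label{total}
Let $j,b\ge1$. On $\A^6=\A^2\times(V/ke)$, with coordinates $(\alpha,\beta,y)$, give $\alpha,\beta$ the weight $j$ and give $y$ the weight $b$. Then the polynomial
$$H(\alpha,\beta,y):=\alpha f(y)+\beta h(y),$$
of weight $j+b(q+1)$, is $3$-nodal. For $\Delta$ one may take the set of singular points of $H=0$ at which $\alpha=0$ or $y=0$.
\end{prop}

\begin{proof}
The singular locus of $H=0$ is given by
$$f=h=0,\qquad \alpha\,\dd f+\beta\,\dd h=0.$$
The set $\Delta$ is closed and $\G_m$-stable. We first check that $\dim\Delta\le2$, by dividing it into three parts. The part where $y=0$ has dimension $2$. The part where $\alpha=\beta=0$ is given by $f=h=0$, and has dimension $2$ by Lemma \ref{pencil}(iv). On the part where $\alpha=0$ and $\beta\ne0$, we have $\dd h=0$ and $f=0$. By Lemma \ref{pencil}(ii) and (iii), this confines $y$ to a set of dimension $1$, so this part also has dimension at most $2$.

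Now consider a singular point with $\alpha\ne0$ and $y\ne0$, and put $t_0:=\beta/\alpha$. Then $[y]$ is a singular point of the surface $f+t_0h=0$. By Lemma \ref{pencil}(i) and Proposition \ref{descend}, we have $[y]=\pi([x_0])$ for a point $[x_0]$ which is fixed by $F_{t_0}$ and at which $\pi$ is \'etale. Lemma \ref{local}(i), applied to the family $F_t$, shows that the divisor $f+th=0$ in $\A^1\times\P^3$ has an equation $Q_0(u_1,u_2,u_3)=0$ of the required kind in an \'etale neighborhood of $(t_0,[y])$. Near our point, the divisor $H=0$ is the pullback of this divisor by the smooth morphism $(\alpha,\beta,y)\mapsto(\beta/\alpha,[y])$. The proposition follows.
\end{proof}

\subsection*{4B. Completion of the proof of Theorem \ref{main}}
The upper bound is Lemma \ref{polar}. We prove the lower bound in two steps.

\smallskip
(i) We first show that for all $j,b\ge1$ we have
$$\mu\bigl(Y,L,\,j+b(q+1)\bigr)\ \ge\ Db^3N_3(q)\ \ge\ \tfrac12D(bq)^3.$$
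By Proposition \ref{total} and Lemma \ref{transverse}, it suffices to exhibit one $\Phi_0\in P$ with at least $Db^3N_3(q)$ transverse points. Take $\varphi$ as in \S3B, and let $S\subset Y$ be the set of the $Db^3N_3(q)$ points lying over the nodes of $f=0$. Choose a section $\alpha$ of $L^{\otimes j}$ vanishing at no point of $S$, and put
$$\Phi_0:=(\alpha,0,\varphi).$$
Near a point of $S$, the composite of $\Phi_0$ with the morphism to $\A^1\times\P^3$ used above is $z\mapsto(0,[\varphi(z)])$. The functions $u_i$ of Lemma \ref{local}(i) restrict to \'etale coordinates on $\{0\}\times\P^3$ centered at the node, and $\varphi$ is \'etale at the points of $S$. So every point of $S$ is a transverse point of $\Phi_0$. [The divisor $H(\Phi_0)=0$ is reducible. Its general deformation $H(\Phi)=0$ is nodal, and the points of $S$ deform to nodes of it.]

\smallskip
(ii) The asserted bound is vacuous unless $d>36p$, which we now assume. Choose a power $q$ of $p$ such that
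$$\sqrt{d/p}\le q\le\sqrt{pd},$$
and write $d=j+b(q+1)$ with $1\le j\le q+1$. Then $b\le d/q$, and so
$$bq=d-j-b\ \ge\ d-1-(q+d/q)\ \ge\ d-1-\sqrt{pd}-\sqrt{d/p}\ \ge\ d-2\sqrt{pd}\ >\ 0.$$
In particular $b\ge1$. By (i),
$$\mu(Y,L,d)\ \ge\ \tfrac12D\bigl(d-2\sqrt{pd}\bigr)^3\ \ge\ \tfrac12D\bigl(d^3-6\sqrt p\,d^{5/2}\bigr),$$
as stated. \qed

\section{Some special cases}\label{sec:special}

Suppose that $q$ is odd. We can then write $Q=\xi^2-R(y)$, where $R=\sum_{i=0}^nc_iy_i^2$ with $c_i\in\F_q^\times$, and take for $e$ the vector $\xi=1$, $y=0$. This gives
$$-\tfrac12f_F=\sum_{i=0}^nc_iy_i^{q+1}-R(y)^{(q+1)/2},$$
which is the equation in the Introduction. By Proposition \ref{descend}, the nodes are the points of $\P^n(\F_q)$ at which $R$ is a nonzero square. For instance, in characteristic $7$ the octic surface
$$y_0^8+y_1^8+y_2^8-y_3^8=(y_0^2+y_1^2+y_2^2-y_3^2)^4$$
has exactly $175$ nodes and no other singular point.

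Table 1 compares some values of $N_n(q)$ with upper bounds valid over $\C$. For $n=3$, the bounds in degrees $5$ and $6$ are due to Beauville \cite{Be} and to Jaffe and Ruberman \cite{JR}, and the others to Miyaoka \cite{Mi}. For $n=4$ they are due to Varchenko \cite{Va}.

\begin{table}[h]
\begin{tabular}{|c|c|c|c|c|}\hline
$n$ & $d=q+1$ & $p$ & $N_n(q)$ & upper bound over $\C$\\ \hline\hline
$3$ & $5$ & $2$ & $32$ & $31$\\
$3$ & $6$ & $5$ & $65$ & $65$\\
$3$ & $8$ & $7$ & $175$ & $174$\\
$3$ & $10$ & $3$ & $369$ & $360$\\
$3$ & $12$ & $11$ & $671$ & $645$\\ \hline
$4$ & $3$ & $2$ & $10$ & $10$\\
$4$ & $4$ & $3$ & $45$ & $45$\\
$4$ & $5$ & $2$ & $136$ & $135$\\
$4$ & $6$ & $5$ & $325$ & $320$\\ \hline
\end{tabular}
\vskip5pt
\caption{Nodal hypersurfaces of small degree}
\end{table}

\begin{rmk}
For odd $q$, the inequality $N_3(q)>\frac49(q+1)q^2$ is equivalent to $q^2-8q+9>0$. So Miyaoka's bound fails in degree $q+1$ for every odd $q\ge7$. By Theorem \ref{main}, it fails in every positive characteristic for all sufficiently large degrees. Our surfaces in these degrees therefore cannot be lifted to characteristic zero together with their nodes, and they give no information on the corresponding problem over $\C$.
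\end{rmk}

\end{document}
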